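\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\To}{\mathbb{T}}
\newcommand{\Hc}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Inrad}{Inrad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Optimal lower bounds for the inner radius of nodal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal order of the universal lower bound for the inner radius of nodal domains in every dimension $d\geq3$, and the optimal constant when $d=3$. On a closed smooth three-manifold, every nodal domain of a Laplace eigenfunction with eigenvalue $\lambda$ has inner radius at least $(\kappa-o(1))(\lambda\log\log\lambda)^{-1/2}$. The absolute constant $\kappa\in[1.414,1.556]$ comes from a covering problem for connected sets, and it is attained on the round sphere and on the square torus. For $d\geq4$ we construct eigenfunctions on $\Sp^d$ and $\To^d$ with a nodal domain of inner radius at most $C\lambda^{-1/2}(\log\lambda)^{-(d-3)/2}$, which matches a lower bound of Charron.
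\end{abstract}

\maketitle

\section{Introduction and main results}

Consider a smooth closed connected Riemannian manifold $(M,g)$ of dimension $d$ and a real eigenfunction $\phi_\lambda$, with $-\Delta_g\phi_\lambda=\lambda\phi_\lambda$. The components of $\{\phi_\lambda\neq0\}$ are its nodal domains. For a nodal domain $\Omega_\lambda$, we write $\Inrad(\Omega_\lambda)$ for the largest radius of a geodesic ball contained in it.

One always has $\Inrad(\Omega_\lambda)\leq C(g)\lambda^{-1/2}$ \cite{BM}, and on surfaces the reverse inequality holds as well \cite{Ma1}. For $d\geq3$, the lower bounds of \cite{Ma1,Ma2,Ge} lose a power of $\lambda$. Charron and Mangoubi \cite{CM} reduced the loss to $(\log\lambda)^{-(d-2)/2}$. The best bounds so far are due to Charron \cite{Ch}:
\begin{equation}\label{eq:charron}
\Inrad(\Omega_\lambda)\geq c(g)\lambda^{-1/2}\cdot
\begin{cases}(\log\log\lambda)^{-1/2}&\text{if } d=3,\\ (\log\lambda)^{-\frac{d-3}{2}}&\text{if } d\geq4.\end{cases}
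\end{equation}
In the other direction, \cite{Ch} gives nodal domains on $\To^d$ of inner radius $o(\lambda^{-1/2})$, with no rate, and asks for the optimal lower bound. We answer this question.

Let $\mathcal L(S)$ be the infimum of the lengths $\Hc(\Sigma)$ of the compact connected sets $\Sigma\subset\R^3$ that pass within distance $1$ of every point of $[0,S]^3$. Put
\[
\theta:=\lim_{S\to\infty}\frac{\mathcal L(S)}{S^3},\qquad \kappa:=\sqrt{2\pi\theta}.
\]
By Lemma \ref{le:theta}, the limit exists and
\[
\sqrt2\leq\kappa\leq\Big(\frac{4\pi}{3\sqrt3}\Big)^{1/2}<1.556 .
\]
Our first result replaces $c(g)$ in dimension three by this absolute constant.

\begin{theorem}\label{th:lower}
Let $(M,g)$ be a smooth closed manifold of dimension $3$ and let $0<\eps<\kappa$. There are $\lambda_0(g,\eps)$ and $R(g,\eps)$ such that, for $\lambda>\lambda_0$, every nodal domain $\Omega_\lambda$ contains a geodesic ball of radius
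\[
(\kappa-\eps)\,\lambda^{-1/2}(\log\log\lambda)^{-1/2}.
\]
Its center can be taken within distance $R\lambda^{-1/2}(\log\log\lambda)^{-1/2}$ of any given maximum point of $|\phi_\lambda|$ in $\Omega_\lambda$.
\end{theorem}

The second result shows that $\kappa$ cannot be increased, and that the order of \eqref{eq:charron} cannot be improved in any dimension. We call \emph{admissible} every positive eigenvalue of the round sphere $\Sp^d$, and every eigenvalue of $\To^d=\R^d/2\pi\Z^d$ that is the square of an odd integer.

\begin{theorem}\label{th:upper}
Let $M$ be $\Sp^d$ or $\To^d$, with $d\geq3$. For every large admissible $\lambda$ there is an eigenfunction $\phi_\lambda$ with a nodal domain $\Omega_\lambda$ such that
\begin{align*}
\Inrad(\Omega_\lambda)&\leq(\kappa+o(1))\,\lambda^{-1/2}(\log\log\lambda)^{-1/2}&&\text{if } d=3,\\
\Inrad(\Omega_\lambda)&\leq C(d)\,\lambda^{-1/2}(\log\lambda)^{-\frac{d-3}{2}}&&\text{if } d\geq4.
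\end{align*}
\end{theorem}

The lemmas behind Theorem \ref{th:lower} also give a short proof of \eqref{eq:charron}, in a local form whose constant depends only on the dimension. This form is close to what the method of \cite{Ch} yields. We include it so that both sides of Corollary \ref{cor:main} are proved here.

\begin{theorem}\label{th:centered}
Let $d\geq3$ and $\lambda>\lambda_0(g)$, and let $x_0$ be a maximum point of $|\phi_\lambda|$ in a nodal domain $\Omega_\lambda$. Let $m\geq2$ be the smallest number such that $|\phi_\lambda|\leq\exp(e^m)|\phi_\lambda(x_0)|$ on the geodesic ball of radius $\lambda^{-1/2}$ about $x_0$. Then $m\leq\log\lambda$, and $\Omega_\lambda$ contains the geodesic ball about $x_0$ of radius
\[
c(d)\lambda^{-1/2}(\log m)^{-1/2}\quad\text{if } d=3,\qquad c(d)\lambda^{-1/2}m^{-\frac{d-3}{2}}\quad\text{if } d\geq4.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
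On $\Sp^d$ or $\To^d$, let $r(\lambda)$ be the infimum of the inner radii of all nodal domains of eigenfunctions with eigenvalue $\lambda$. As $\lambda\to\infty$ through admissible values,
\[
r(\lambda)\sim\frac{\kappa}{\sqrt{\lambda\log\log\lambda}}\quad\text{if } d=3,\qquad
r(\lambda)\asymp\lambda^{-1/2}(\log\lambda)^{-\frac{d-3}{2}}\quad\text{if } d\geq4.
\]
\end{corollary}

We do not determine the optimal constant for $d\geq4$, nor the numerical value of $\theta$.

The lower bounds follow the scheme of \cite{CM,Ch}. Near a nodal maximum the complement of $\Omega_\lambda$ has small capacity (see also \cite{Li,GM}), and $\phi_\lambda$ grows doubly exponentially wherever this complement is thin. We replace the annuli and rearrangements of \cite{Ch} by a path of steepest ascent and a test measure carried by it, which lose no constant. We then pass to the limit by the density argument used to prove Go\l\k{a}b's semicontinuity theorem \cite[\S4.4]{AT}.

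The examples are balls from which a tree or a network of thin tubes has been removed, in the spirit of \cite{RT,CiM} and of the example in \cite{Ch}. We write down a potential with poles in the tubes and push the poles out along the tubes. This is Runge's idea, made quantitative by duality as in R\"uland and Salo \cite{RS}. The last step is a version, with exponentially small error, of the inverse localization theorems of Enciso, Peralta-Salas, Torres de Lizaur and Garc\'ia-Ruiz \cite{EPT,EGP}. Approximation by toral eigenfunctions in dimension three is also the subject of \cite{Ex}.

\section{Notation and tools}

\subsection{Notation}
\begin{itemize}
\item We always have $d\geq3$, and $\lambda$ is large. In Sections \ref{sec:chains} and \ref{sec:blowup}, the constants $c,C$ depend only on $d$, while the threshold for $\lambda$ may depend on $g$. In Sections \ref{sec:approx} and \ref{sec:examples}, they may also depend on the parameters fixed there, but never on $\lambda$.
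\item The \emph{wavelength chart} at $x_0\in M$ is a system of normal coordinates at $x_0$ for the metric $\lambda g$. We only use it on balls of fixed radius. On such a ball the metric is Euclidean up to $O(\lambda^{-1})$ in every $C^k$ norm, uniformly in $x_0$.
\item A \emph{solution} is a real function $u$ with $(\Delta+1)u=0$, where $\Delta$ is the Laplacian of $\lambda g$. Thus $\phi_\lambda$ is a solution.
\item Balls $B_r(x)$, distances, gradients and volumes $|\cdot|$ in the chart are Euclidean, unless they carry a subscript $g$, which refers to $\lambda g$. The balls $B_r:=B_r(0)$ are also geodesic balls.
\item For a unit vector $\xi$ we put $\pi_\xi(x):=x\cdot\xi$. The total variation of a measure $\mu$ is $\|\mu\|$.
\end{itemize}

\subsection{Connected sets of finite length}
A \emph{continuum} is a nonempty compact connected set. A \emph{network} is a connected finite union of segments. We use the following standard facts.
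\begin{itemize}
\item A bounded sequence of continua has a subsequence that converges to a continuum in the Hausdorff distance. A continuum $\Sigma$ of finite length is arcwise connected and is the image of a Lipschitz curve. Moreover $\Hc(\Sigma\cap B_r(z))\sim2r$ as $r\to0$ for $\Hc$-almost every $z\in\Sigma$. See \cite[Chapter 3]{Fa}.
\item If $\tau$ is a Radon measure, $A$ is a Borel set and $t>0$, then by \cite[Theorem 2.56]{AFP},
\begin{equation}\label{eq:density}
\limsup_{r\to0}\frac{\tau(\overline{B_r(z)})}{2r}\geq t\ \text{ for all } z\in A\quad\Longrightarrow\quad\tau\geq t\,\Hc|_A .
\end{equation}
\end{itemize}
The next two lemmas are also of a standard kind. For background on the problem that defines $\mathcal L$, see \cite{MT,CT}.

\begin{lemma}\label{le:tangent}
Let $\Sigma$ be a continuum with $0<\Hc(\Sigma)<\infty$. Through $\Hc$-almost every $z\in\Sigma$ passes a line $l$ with the following property. For every $\eta\in(0,1)$ and all small $r$, each point of $\Sigma\cap B_{2r}(z)$ is within $\eta r$ of $l$, and each point of $l\cap B_{2r}(z)$ is within $\eta r$ of $\Sigma$.
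\end{lemma}

\begin{proof}
Write $\Sigma$ as the image of a Lipschitz curve $\gamma$. By the area formula, almost every $z\in\Sigma$ is a point of density one of the form $\gamma(t_0)$, where $\gamma'(t_0)$ exists and is nonzero. Let $l$ be the tangent line of $\gamma$ at $t_0$. The second assertion is then clear. Also, the part of $\Sigma\cap B_{4r}(z)$ within $o(r)$ of $l$ has length at least $8r-o(r)$. By connectedness, a point of $\Sigma\cap B_{2r}(z)$ at distance at least $\eta r$ from $l$ would add a further length $\eta r/2$. For small $r$ this contradicts density one.
\end{proof}

\begin{lemma}\label{le:theta}
The limit $\theta$ exists, $1/\pi\leq\theta\leq2/(3\sqrt3)$, and $\mathcal L(S)\geq\theta S^3-2$ for every $S>0$. If $b>\kappa$, there are $V\in(0,1)$, $S>0$ and a network $\Gamma_0\subset[0,S]^3$ such that
\begin{enumerate}
\item $\Gamma_0$ contains the edges of the cube and passes within distance $b$ of each point of the cube;
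\item the lengths of the segments of $\Gamma_0$ add up to less than $VS^3/(2\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tile $[0,nS]^3$ by $n^3$ cubes and place in each a translate of a competitor for $\mathcal L(S)$. Translates that belong to adjacent cubes are at distance at most $2$, so $\mathcal L(nS)\leq n^3(\mathcal L(S)+2)$. Since $\mathcal L$ is nondecreasing, $\limsup_{S'\to\infty}\mathcal L(S')/S'^3\leq(\mathcal L(S)+2)/S^3$ for every $S$. Hence the limit exists and $\mathcal L(S)\geq\theta S^3-2$. Parallel lines through a triangular lattice of side $\sqrt3$, joined in one face of the cube, give $\theta\leq2/(3\sqrt3)$.

Projecting a competitor $\Sigma$ onto the cube gives a competitor that is no longer, so we may assume $\Sigma\subset[0,S]^3$. A finite $\eta$-dense subset of $\Sigma$ lies in a finite tree of arcs contained in $\Sigma$. Replacing the arcs by chords gives a network in the cube, of total length at most $\Hc(\Sigma)$, that passes within $1+\eta$ of each point of the cube. Attaching a segment of length $\ell$ by one endpoint increases the volume of the $t$-neighborhood of a set by at most $\pi t^2\ell$. Therefore $S^3\leq\pi\mathcal L(S)+4\pi/3$, and $\theta\geq1/\pi$.

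Finally, choose $b_1\in(\kappa,b)$ and $V\in(\kappa^2/b_1^2,1)$. After scaling, the same construction gives networks in $[0,S]^3$ of total length at most $(\theta/b_1^2+o(1))S^3$ that pass within $b$ of each point. Adding the edges of the cube and joining them to the network costs $O(S)$. Now take $S$ large.
\end{proof}

\subsection{Eigenfunctions and elliptic estimates}

\begin{theorem}[Donnelly and Fefferman \cite{DF}]\label{th:DF}
There are $r_0(g)$ and $C(g)$ such that doubling a geodesic ball of radius $r\leq r_0$ multiplies the supremum of $|\phi_\lambda|$ on it by at most $e^{C(g)\sqrt\lambda}$.
\end{theorem}

\begin{theorem}[Logunov and Malinnikova {\cite[Theorem 2.1]{LM}}]\label{th:LM}
There are $C_0\geq1$ and $\beta\in(0,1)$, depending only on $d$, such that the following holds for large $\lambda$. If $r\leq1$, $u$ is a solution in $B_{2r}(x)$, and $E\subset B_r(x)$ has measure at least $2^{-d}|B_r|$, then
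\[
\sup_{B_r(x)}|u|\leq C_0\Big(\sup_E|u|\Big)^\beta\Big(\sup_{B_{2r}(x)}|u|\Big)^{1-\beta}.
\]
\end{theorem}

The theorem in \cite{LM} is stated for equations $\operatorname{div}(A\nabla U)=0$ with $A$ uniformly elliptic and Lipschitz. The form above follows by applying it to $U(x,t)=u(x)e^t$ on $B_{2r}(x)\times(-2r,2r)$, rescaled to unit size. We also use the interior gradient estimate for solutions,
\begin{equation}\label{eq:gradient}
\sup_{B_{r/2}(x)}|\nabla u|\leq\frac Cr\sup_{B_r(x)}|u|\qquad(r\leq1).
\end{equation}

\subsection{Lattice points on spheres}
The following special case of \cite[Theorem 1.2]{Sa} is needed only for the torus. The local solubility conditions of that theorem hold by the four squares theorem.

\begin{theorem}[Sardari]\label{th:sardari}
If $d\geq4$ and $n$ is a large odd integer, then every point of $\Sp^{d-1}$ is within $n^{-1/7}$ of the set $\mathcal E_d(n):=\{\xi/\sqrt n:\xi\in\Z^d,\ |\xi|^2=n\}$.
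\end{theorem}

The quaternion map $q\mapsto qi\bar q$ is a Lipschitz surjection $\Sp^3\to\Sp^2$ that sends $\mathcal E_4(n)$ into $\mathcal E_3(n^2)$. Consequently, for every $d\geq3$ and every odd square $\lambda$, the set $\mathcal E_d(\lambda)$ is $O(\lambda^{-1/14})$-dense in $\Sp^{d-1}$.

\section{Estimating the capacity of the complement of a nodal domain along chains}\label{sec:chains}

Let $x_0$ be a maximum point of $|\phi_\lambda|$ in a nodal domain $\Omega$. In the wavelength chart at $x_0$, put
\[
u:=\phi_\lambda/\phi_\lambda(x_0),\qquad v:=u\mathbf 1_\Omega .
\]
Then $v$ is Lipschitz, $\nabla v=\mathbf 1_\Omega\nabla u$ almost everywhere, $0\leq v\leq1$ and $v(0)=1$. Let $m$ be as in Theorem \ref{th:centered}. We begin with an upper bound for the energy of $v$ that has the exact leading constant.

\begin{lemma}\label{le:energy}
For $0<r\leq2$,
\begin{equation}\label{eq:energy}
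\frac d{2|\partial B_r|}\int_{\partial B_r}(1-v^2)+\int_0^r\frac{s}{|B_s|}\int_{B_s}|\nabla v|^2\,dx\,ds\leq\big(1+O(\lambda^{-1})\big)\frac{r^2}2 .
\end{equation}
In particular, for $0<r\leq1$,
\begin{equation}\label{eq:crude}
\int_{B_r}(1-v)\leq Cr^{d+2},\qquad\int_{B_r}|\nabla v|^2\leq Cr^d .
\end{equation}
Moreover, $m\leq\log\lambda$.
\end{lemma}

\begin{proof}
The function $v^2$ is $C^{1,1}$, and $\Delta(1-v^2)=2v^2-2|\nabla v|_g^2$ almost everywhere. Write the volume element as $dV_g=a\,dx$, and let $I(r):=\int_{\Sp^{d-1}}\big((1-v^2)a\big)(r\omega)\,d\omega$. Then $I\geq0$ and $I(0)=0$. Since $\partial_r\log a=O(\lambda^{-1})$, the divergence theorem gives
\[
I'(r)\leq2r^{1-d}\int_{B_r}\big(1-|\nabla v|_g^2\big)\,dV_g+\frac{C(g)}\lambda I(r).
\]
Multiply by $e^{-C(g)r/\lambda}$, integrate, and use $|B_s|=|\Sp^{d-1}|s^d/d$. This gives \eqref{eq:energy}. The first bound in \eqref{eq:crude} follows from $1-v\leq1-v^2$. The second follows from \eqref{eq:energy} at radius $2r$, keeping only $s\in[r,2r]$.

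By \eqref{eq:crude}, $\Omega$ fills at least half of $B_{r_1}$ for some $r_1=r_1(d)\in(0,1)$. Theorem \ref{th:LM} with $E=\Omega\cap B_{r_1}$ and Theorem \ref{th:DF} give
\[
\sup_{B_{r_1}}|u|\leq C_0\Big(e^{C(g)\sqrt\lambda}\sup_{B_{r_1}}|u|\Big)^{1-\beta}.
\]
After a bounded number of further doublings we get $\sup_{B_1}|u|\leq e^{C'(g)\sqrt\lambda}$. Hence $m\leq\log\lambda$ for large $\lambda$.
\end{proof}

Next we show that any point where $|u|$ is large starts a path along which the complement of $\Omega$ is almost always thick. The growth step \eqref{eq:growth} is that of \cite[Lemma 3.2]{CM}.

\begin{lemma}\label{le:chain}
There are $L(d)\geq e$ and $C_1(d)\geq1$ with the following property. Let $p\in B_{1/2}$, $|u(p)|\geq L$ and $0<\sigma\leq1/10$. Then there are points $p=p_0,p_1,\dots,p_n$ in $B_1$ such that
\begin{enumerate}
\item $|p_{i+1}-p_i|=2\sigma$, $|p_n|\geq3/4$, and the balls $B_\sigma(p_i)$ are disjoint;
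\item $|B_\sigma(p_i)\setminus\Omega|\geq\frac12|B_\sigma|$ for all but at most $C_1m$ indices $i$.
\end{enumerate}
\end{lemma}

We call the polygonal path through these points a \emph{$\sigma$-chain} from $p$. The indices that satisfy the inequality in (2) are called \emph{thick}.

\begin{proof}
Let $\psi:=1-|x|^2/4$. In $B_1$ we have $3/4\leq\psi\leq1$ and $(\Delta+1)\psi<0$. The function $F:=|u|/\psi$ has no positive local maximum in $B_1$. Indeed, if it had one of value $t$ at $x$, say with $u(x)>0$, then $u-t\psi$ would have a local maximum at $x$, although $\Delta(u-t\psi)(x)=-t(\Delta+1)\psi(x)>0$.

As long as $p_i\in B_{3/4}$, let $p_{i+1}$ be a maximum point of $F$ on $\overline{B_{2\sigma}(p_i)}$. Then $|p_{i+1}-p_i|=2\sigma$ and $F(p_{i+1})>F(p_i)$. For $k\geq i+2$ we have $F(p_k)>F(p_{i+1})$, and so $|p_k-p_i|>2\sigma$. The balls $B_\sigma(p_i)$ are therefore disjoint and the process stops. This proves (1).

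If $i<n$ is not thick, Theorem \ref{th:LM} with $E=B_\sigma(p_i)\cap\Omega$ gives $\frac34F(p_i)\leq C_0F(p_{i+1})^{1-\beta}$. Since $F(p_i)\geq L$ and $1/(1-\beta)>1+\beta$, for $L$ large this implies
\begin{equation}\label{eq:growth}
F(p_{i+1})\geq F(p_i)^{1+\beta}.
\end{equation}
Along the chain, $\log F$ increases and stays between $1$ and $e^{m+1}$. So \eqref{eq:growth} occurs at most $(m+1)/\log(1+\beta)$ times.
\end{proof}

The following lemma provides starting points for chains.

\begin{lemma}\label{le:start}
Let $0<t\leq r\leq1/2$ and $z\in\overline{B_r}\setminus\Omega$. If $|u|<L$ on $B_t(z)$, then $t^d\leq Cr^{d+2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:gradient}, $v$ is $CL/t$-Lipschitz on $B_{t/2}(z)$. As $v(z)=0$, we get $v\leq1/2$ on a ball $B_{ct}(z)\subset B_{2r}$. Now apply \eqref{eq:crude}.
\end{proof}

The capacity of the complement of $\Omega$ near a chain is at least that of a straight cylinder of radius $\sigma$, up to lower order terms if $d=3$ and up to a constant factor if $d\geq4$.

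\begin{lemma}\label{le:capacity}
Let $\Gamma$ be a $\sigma$-chain, $r\geq\sigma$, $z\in\R^d$, and let $\xi$ be a unit vector. Let $w$ be a compactly supported Lipschitz function on $\R^d$ that equals $1$ on $B_{r+2\sigma}(z)\setminus\Omega$. Then
\[
P\int|\nabla w|^2\geq\big|\pi_\xi(\Gamma\cap B_r(z))\big|-2C_1m\sigma,\qquad
P:=\begin{cases}\frac1{2\pi}\log\frac r\sigma+C&\text{if } d=3,\\ C\sigma^{3-d}&\text{if } d\geq4.\end{cases}
\]
\end{lemma}

\begin{proof}
Every point of $\Gamma$ is within $\sigma$ of a vertex. We can therefore partition $\pi_\xi(\Gamma\cap B_r(z))$ into Borel sets $T_i\subset[\pi_\xi(p_i)-\sigma,\pi_\xi(p_i)+\sigma]$, indexed by vertices $p_i\in B_{r+\sigma}(z)$. For thick $i$, let $\nu_i$ be the normalized Lebesgue measure on $B_\sigma(p_i)\setminus\Omega$. Put
\[
\nu:=\sum_{i\text{ thick}}|T_i|\,\nu_i .
\]
Then $\|\nu\|\geq|\pi_\xi(\Gamma\cap B_r(z))|-2C_1m\sigma$, and $w=1$ almost everywhere with respect to $\nu$.

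For all $x$ and $t$ we have
\[
\nu(B_t(x))\leq\min\big(C\sigma^{1-d}t^d,\ 2t+4\sigma,\ 2r\big).
\]
The first bound holds because the balls $B_\sigma(p_i)$ are disjoint. The second holds because the sets $T_i$ that contribute are disjoint and lie within $t+2\sigma$ of $\pi_\xi(x)$. The third bounds $\|\nu\|$. Use these three bounds for $t\leq\sigma$, $\sigma\leq t\leq r$ and $t\geq r$, respectively. The Newtonian potential of $\nu$ then satisfies
\[
U^\nu(x)=\frac1{|\Sp^{d-1}|}\int_0^\infty\nu(B_t(x))\,t^{1-d}\,dt\leq P .
\]
Finally,
\[
\|\nu\|^2=\Big(\int\nabla w\cdot\nabla U^\nu\Big)^2\leq\int|\nabla w|^2\int U^\nu\,d\nu\leq P\|\nu\|\int|\nabla w|^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:centered}]
The bound on $m$ is in Lemma \ref{le:energy}. Let $r$ be the distance from $0$ to the complement of $\Omega$. Since $m\geq2$, we may assume that $r$ is smaller than a constant depending on $d$. Lemma \ref{le:start} with $t=r$ then gives $p\in B_{2r}$ with $|u(p)|\geq L$. Let $\Gamma$ be a $\sigma$-chain from $p$ with $\sigma:=r/(4C_1m)$. It leaves $B_r(p)$, so $|\pi_\xi(\Gamma\cap B_r(p))|\geq r$ for some $\xi$.

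Let $w:=\chi(1-v)$, where $\chi$ is a cutoff that equals $1$ on $B_{4r}$, is supported in $B_{5r}$, and has $|\nabla\chi|\leq2/r$. By \eqref{eq:crude}, $\int|\nabla w|^2\leq Cr^d$. Lemma \ref{le:capacity} gives $r/2\leq CPr^d$. This says that $r^2\geq c/\log m$ if $d=3$, and $r^2\geq cm^{3-d}$ if $d\geq4$.
\end{proof}

\section{Blowing up around nodal maxima: completing the proof of Theorem \ref{th:lower}}\label{sec:blowup}

Let $d=3$, and suppose that Theorem \ref{th:lower} fails for some $\eps$. Then there are $\lambda_j\to\infty$, nodal domains $\Omega_j$ and maximum points for which its conclusion fails with $R=j$. Let $u_j$ and $v_j$ be as in Section \ref{sec:chains}, and put
\[
\Lambda_j:=\log\log\lambda_j,\qquad\delta_j:=\Lambda_j^{-1/2},\qquad f_j(x):=\delta_j^{-1}\big(1-v_j(\delta_jx)\big).
\]
Our assumption implies that
\begin{equation}\label{eq:dense}
\limsup_{j\to\infty}\dist\big(y,\delta_j^{-1}\Omega_j^c\big)\leq\kappa-\eps\qquad\text{for every } y\in\R^3 .
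\end{equation}

By \eqref{eq:crude}, for each fixed $s$ and large $j$ we have $\int_{B_s}|\nabla f_j|^2\leq Cs^3$ and $\int_{B_s}|f_j|\leq C\delta_js^5$. The Poincar\'e inequality and Rellich's theorem show that $f_j\to0$ in $L^2_{\rm loc}$. After passing to a subsequence, $|\nabla f_j|^2dx$ converges weakly to a Radon measure $\tau$ on $\R^3$. By \eqref{eq:energy} at radius $r\delta_j$ and Fatou's lemma, $\int_0^rs\,\tau(B_s)|B_s|^{-1}ds\leq r^2/2$ for every $r$. Hence
\begin{equation}\label{eq:tauupper}
\liminf_{s\to\infty}\frac{\tau(B_s)}{|B_s|}\leq1 .
\end{equation}
We will contradict this by showing that $\tau$ dominates $2\pi$ times the length of any limit of chains.

\begin{lemma}\label{le:golab}
Let $T>0$, and let $p_j$ be a bounded sequence with $|u_j(\delta_jp_j)|\geq L$. Take a $\sigma_j$-chain from $\delta_jp_j$, where $\sigma_j:=\delta_j/(\Lambda_j\log\lambda_j)$. Dilate it by $\delta_j^{-1}$, stop it when it first reaches distance $T$ from $p_j$, and call the result $\Gamma_j$. If $\Gamma_j\to\Sigma$ in the Hausdorff distance along a subsequence, then $\tau\geq2\pi\Hc|_\Sigma$.
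\end{lemma}

\begin{proof}
We work along that subsequence. We first claim that, for every ball $B_r(z)$ and all unit vectors $\xi_j$,
\begin{equation}\label{eq:proj}
\tau\big(\overline{B_r(z)}\big)\geq2\pi\limsup_{j\to\infty}\big|\pi_{\xi_j}(\Gamma_j\cap B_r(z))\big| .
\end{equation}
Let $\chi$ be a smooth cutoff that equals $1$ near $\overline{B_r(z)}$. Apply Lemma \ref{le:capacity} in the ball $B_{\delta_jr}(\delta_jz)$ to $w(x):=\delta_j(\chi f_j)(x/\delta_j)$. Since $f_j\to0$ in $L^2_{\rm loc}$,
\[
\int|\nabla w|^2=\delta_j^3\int|\nabla(\chi f_j)|^2=\delta_j^3\Big(\int\chi^2\,d\tau+o(1)\Big).
\]
Also $P=\frac1{2\pi}\log(r\Lambda_j\log\lambda_j)+C=(1+o(1))/(2\pi\delta_j^2)$, and $m\sigma_j=o(\delta_j)$ because $m\leq\log\lambda_j$. Divide by $\delta_j$, let $j\to\infty$, and let $\chi$ decrease to the indicator of $\overline{B_r(z)}$. This proves \eqref{eq:proj}.

Let $z\in\Sigma$ and $r<T/2$. The path $\Gamma_j$ comes within $o(1)$ of $z$ and is not contained in $B_r(z)$. It therefore has a subpath in $B_r(z)$ of diameter at least $r-o(1)$. By \eqref{eq:proj}, $\tau(\overline{B_r(z)})\geq2\pi r$. By \eqref{eq:density}, the continuum $\Sigma$ has finite length.

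Now let $z$ and $l$ be as in Lemma \ref{le:tangent}, and let $\xi$ be the direction of $l$. We translate so that $z=0$. Fix $\eta<1/5$ and a small $r$. For large $j$, each point of $\Gamma_j\cap B_r$ is at distance less than $2\eta r$ from $l$, and each point of $l\cap B_r$ is at distance less than $2\eta r$ from $\Gamma_j$. Suppose that $\pi_\xi(\Gamma_j\cap B_r)$ omits two values $t_1,t_2$ with $|t_i|\leq(1-\eta)r$ and $t_2-t_1>4\eta r$. The cylinder
\[
Z:=\{x: t_1<\pi_\xi(x)<t_2,\ \dist(x,l)<3\eta r\}
\]
has its closure in $B_r$. The path $\Gamma_j$ meets $Z$ but not $\partial Z$, so it lies in $Z$. This is impossible, as its diameter is at least $T$. Hence $|\pi_\xi(\Gamma_j\cap B_r)|\geq(2-6\eta)r$.

By \eqref{eq:proj}, it follows that $\liminf_{r\to0}\tau(\overline{B_r(z)})/(2r)\geq2\pi$ for $\Hc$-almost every $z\in\Sigma$. We conclude with \eqref{eq:density}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
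Put $\eta:=\eps/4$ and $b:=\kappa-\eta$. Let $Q$ be any closed cube of side $S$, let $T:=\sqrt S$, and let $Y$ be a finite $\eta$-dense subset of $Q$.

Fix $y\in Y$. By \eqref{eq:dense}, for large $j$ there is $z_j\in\delta_j^{-1}\Omega_j^c$ with $|z_j-y|\leq\kappa-\eps+\eta$. Apply Lemma \ref{le:start} at $\delta_jz_j$, with $t=\eta\delta_j$ and $r$ a fixed large multiple of $\delta_j$. Its conclusion fails for large $j$, so there is $p_j\in B_\eta(z_j)$ with $|u_j(\delta_jp_j)|\geq L$. Lemma \ref{le:golab} now gives a continuum $\Sigma_y\subset\overline{B_{b+T}(y)}$ of diameter at least $T$ with
\[
\dist(y,\Sigma_y)\leq b-\eta,\qquad\tau\geq2\pi\Hc|_{\Sigma_y}.
\]
The union $\Sigma:=\bigcup_{y\in Y}\Sigma_y$ passes within distance $b$ of each point of $Q$, and $\tau\geq2\pi\Hc|_\Sigma$. It lies in the closed cube $Q'$ of side $S+2(b+T)$ concentric with $Q$.

Each component of $\Sigma$ has length at least $T$, so there are at most $\Hc(\Sigma)/T$ components. Their closed $b$-neighborhoods all meet the connected set $Q$, and they cover it. Hence $\Sigma$ can be made connected by adding at most $\Hc(\Sigma)/T$ segments of length at most $2b$. By Lemma \ref{le:theta},
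\[
\Big(1+\frac{2b}T\Big)\Hc(\Sigma)\geq b\,\mathcal L(S/b)\geq\frac{\theta S^3}{b^2}-2b .
\]
Thus $\tau(Q')\geq(\kappa^2/b^2-o(1))|Q'|$ as $S\to\infty$, uniformly in the position of $Q'$. Since $b<\kappa$, we can fix $S$ and $\eta'>0$ so that $\tau(Q')\geq(1+\eta')|Q'|$ for all translates of $Q'$. As $s\to\infty$, disjoint translates of $Q'$ fill a proportion of $B_s$ that tends to one. This contradicts \eqref{eq:tauupper}.
\end{proof}

\section{Approximating potentials by eigenfunctions}\label{sec:approx}

From now on $M$ is $\Sp^d$ or $\To^d$, $\lambda$ is admissible, and $R\geq1$ is fixed. In a wavelength chart the metric is $dr^2+s(r)^2d\omega^2$. Here $s(r)=\sqrt\lambda\sin(r/\sqrt\lambda)$ on the sphere and $s(r)=r$ on the torus.

\begin{lemma}\label{le:global}
For large admissible $\lambda$ and every solution $U$ in a neighborhood of $\overline{B_{3R}}$, there is a real $\phi$ in the $\lambda$-eigenspace of $M$ such that
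\[
\sup_{B_R}|\phi-U|\leq\exp(-\lambda^{1/25})\sup_{B_{3R}}|U| .
\]
\end{lemma}

\begin{proof}
Normalize so that $\sup_{B_{3R}}|U|=1$, and let $N:=\lfloor\lambda^{1/20}\rfloor$. Expand $U(r\omega)$ in spherical harmonics in $\omega$. A coefficient $F(r)$ of degree $\ell$ satisfies
\begin{equation}\label{eq:ode}
F''+(d-1)\frac{s'}sF'+\Big(1-\frac{\ell(\ell+d-2)}{s^2}\Big)F=0 .
\end{equation}
The solutions of \eqref{eq:ode} that are bounded at $0$ form a line, and they vanish at $0$ if $\ell\geq1$. Let $\ell\geq5R$. Since $s\leq r$ and $s'/s\leq1/r$, on $(0,3R]$ the coefficient of $F$ in \eqref{eq:ode} is negative and $r^{\ell/2}$ is a supersolution. The maximum principle gives $|F(r)|\leq(r/3R)^{\ell/2}|F(3R)|$.

Let $U^N$ be the sum of the terms of degree at most $N$; it is a solution. Parseval's identity gives $\|U-U^N\|_{L^2(B_{2R})}\leq C(2/3)^{N/2}$. By interior estimates,
\begin{equation}\label{eq:tail}
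\sup_{B_R}|U-U^N|\leq C(2/3)^{N/2}.
\end{equation}

On the sphere, $\lambda=k(k+d-1)$ with $k\geq N$. For a spherical harmonic $Y_\ell$ of degree $\ell\leq k$ on $\Sp^{d-1}$, the function $\sin^\ell\vartheta\;C_{k-\ell}^{\ell+(d-1)/2}(\cos\vartheta)\,Y_\ell(\omega)$ is a $\lambda$-eigenfunction on $\Sp^d$. Here $\vartheta=r/\sqrt\lambda$ and $C^\alpha_n$ is a Gegenbauer polynomial. So $U^N$ is itself the restriction of an element of the eigenspace, and \eqref{eq:tail} proves the lemma.

On the torus we use the classical formula
\[
\int_{\Sp^{d-1}}Y_\ell(\omega)e^{ix\cdot\omega}d\omega=(2\pi)^{d/2}i^\ell|x|^{1-d/2}J_{\ell+d/2-1}(|x|)\,Y_\ell(x/|x|)
\]
and the bound $J_\alpha(1)\geq2^{-\alpha-1}/\Gamma(\alpha+1)$ for $\alpha\geq0$, which follows from the power series. Comparing coefficients on $|x|=1$, we obtain
\[
U^N(x)=\int_{\Sp^{d-1}}p(\omega)e^{ix\cdot\omega}d\omega,\qquad\|p\|_{L^1}\leq(CN)^{N+d}.
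\]
By the remark after Theorem \ref{th:sardari}, each point of $\Sp^{d-1}$ is within angular distance $1/(4N)$ of $\mathcal E:=\mathcal E_d(\lambda)$. Bernstein's inequality on great circles then gives $\max_{\Sp^{d-1}}|q|\leq2\max_{\mathcal E}|q|$ for all polynomials $q$ of degree at most $2N$. By the Hahn--Banach theorem, there are complex numbers $a_\omega$ such that, for all these $q$,
\[
\sum_{\omega\in\mathcal E}a_\omega q(\omega)=\int_{\Sp^{d-1}}pq,\qquad\sum_{\omega\in\mathcal E}|a_\omega|\leq2\|p\|_{L^1}.
\]
The function $\phi(x):=\operatorname{Re}\sum_{\mathcal E}a_\omega e^{ix\cdot\omega}$ belongs to the eigenspace, written in the wavelength chart. Expanding $e^{ix\cdot\omega}$ to order $2N$ gives
\[
\sup_{B_R}|\phi-U^N|\leq3(CN)^{N+d}\frac{R^{2N+1}}{(2N+1)!}\leq e^{-N}
\]
for large $N$. Together with \eqref{eq:tail}, this proves the lemma.
\end{proof}

We now introduce the potentials. Let $h_\lambda$ be the radial solution with $h_\lambda(0)=1$. It converges locally uniformly to its Euclidean counterpart $h$, which is the average of $\cos(x\cdot\omega)$ over $\omega\in\Sp^{d-1}$. In particular $1-|x|^2/(2d)\leq h\leq1$, and the Bessel function $h$ takes negative values. A second solution of \eqref{eq:ode} with $\ell=0$ is
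\[
\Phi_\lambda(r):=\frac{h_\lambda(r)}{|\Sp^{d-1}|}\int_r^1\frac{dt}{s(t)^{d-1}h_\lambda(t)^2}\qquad(0<r\leq1),
\]
continued to $r>1$ by the equation. Put
\[
G_\lambda(x,y):=\Phi_\lambda(\dist_g(x,y)),\qquad G_\lambda\mu(x):=\int G_\lambda(x,y)\,d\mu(y).
\]
The kernel $G_\lambda$ is symmetric. Since the curvature is constant, it is a solution in each variable off the diagonal. Its Euclidean counterpart $G$ is a fundamental solution of $-(\Delta+1)$ on $\R^d$.

The formula for $\Phi_\lambda$ shows that, uniformly on bounded sets,
\begin{equation}\label{eq:kernel}
|x-y|^{d-2}G_\lambda(x,y)\longrightarrow|x-y|^{d-2}G(x,y).
\end{equation}
The limit is a continuous function of $|x-y|$, with value $1/((d-2)|\Sp^{d-1}|)$ at $0$. Hence, on $B_{2dR+2}$ and for large $\lambda$,
\begin{equation}\label{eq:kernelbounds}
c'|x-y|^{2-d}-C'\leq G_\lambda(x,y),\qquad|G_\lambda(x,y)|\leq C'|x-y|^{2-d},
\end{equation}
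with positive constants $c',C'$ that depend only on $d$ and $R$.

The next lemma says that poles can be removed if they can escape along paths whose quasihyperbolic length is a small multiple of $\log\lambda$.

\begin{lemma}\label{le:runge}
There is $c_*(d)>0$ such that the following holds for fixed $R,A\geq1$ and $\eps\in(0,1)$, and for all large admissible $\lambda$. Let $K\subset\overline{B_R}$ be compact and nonempty, and put $\varrho(x):=\min(1,\dist(x,K))$. Let $|c_0|\leq A$, and let $\mu$ be a positive measure with $\|\mu\|\leq A$. Assume that each $y\in\supp\mu$ is joined to $\partial B_{2dR}$ by a path $\gamma\subset\overline{B_{2dR}}\setminus K$ with
\begin{equation}\label{eq:escape}
\int_\gamma\frac{|dx|}{\varrho(x)}\leq c_*\log\lambda .
\end{equation}
Then some real $\phi$ in the $\lambda$-eigenspace satisfies $|\phi-(c_0h_\lambda-G_\lambda\mu)|\leq\eps$ on $K$.
\end{lemma}

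\begin{proof}
Choose $c_*$ so that $17c_*\log(1/\beta)=1/40$, and put
\[
m_*:=c_*\log\lambda,\qquad\alpha:=\beta^{17m_*+1}=\beta\lambda^{-1/40},\qquad\mathcal S:=\{x:2dR-1\leq|x|\leq2dR+1\}.
\]
Let $\nu$ be a signed measure on $K$ with $\|\nu\|\leq1$. The function $w:=G_\lambda\nu$ is a solution outside $K$. Put $t:=\max_{\mathcal S}|w|$. We first propagate the bound $t$ from $\mathcal S$ to a point $y\in\supp\mu$.

The function $\varrho$ is $1$-Lipschitz and equals $1$ at the endpoint $x_0\in\partial B_{2dR}$ of $\gamma$. So \eqref{eq:escape} implies $\varrho\geq e^{-m_*}$ on $\gamma$. Travel along $\gamma$ from $x_0$ to $y$. Let $x_{i+1}$ be the first point after $x_i$ at distance $\varrho(x_i)/16$ from it, or $y$ if there is no such point. Every step but the last contributes at least $1/17$ to \eqref{eq:escape}. Hence $x_n=y$ for some $n\leq17m_*+1$.

Let $b_i$ be the ball of radius $\varrho(x_i)/8$ about $x_i$. Then $b_0\subset\mathcal S$ and $b_{i+1}\subset2b_i$. The ball $4b_i$ is at distance at least $e^{-m_*}/2$ from $K$, so $|w|\leq D:=Ce^{(d-2)m_*}$ on it by \eqref{eq:kernelbounds}; we take $C\geq1$. The numbers $s_i:=\sup_{b_i}|w|/D$ are at most $1$. Theorem \ref{th:LM}, applied to $b_i\subset2b_i\subset4b_i$, gives $s_{i+1}\leq C_0s_i^\beta$. Iterating,
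\[
|w(y)|\leq Ds_n\leq C_0^{1/(1-\beta)}Ds_0^{\alpha}\leq C_0^{1/(1-\beta)}D\,t^\alpha .
\]

Put $D':=C_0^{1/(1-\beta)}AD$ and $H:=(3D'/\eps)^{1/\alpha}$. By symmetry of the kernel,
\begin{equation}\label{eq:dual}
\int G_\lambda\mu\,d\nu=\int w\,d\mu\leq D't^\alpha\leq\frac\eps3+Ht .
\end{equation}
For the last inequality, consider separately $t\leq1/H$ and $t\geq1/H$. Also, $\log H\leq C\lambda^{1/40}\log\lambda$.

Let $\mathcal C\subset C(K)$ be the convex set of potentials $G_\lambda\mu'$ of signed measures $\mu'$ on $\mathcal S$ with $\|\mu'\|\leq H$. By the Hahn--Banach theorem and \eqref{eq:dual},
\[
\dist_{C(K)}(G_\lambda\mu,\mathcal C)=\sup_{\|\nu\|\leq1}\Big(\int G_\lambda\mu\,d\nu-H\max_{\mathcal S}|G_\lambda\nu|\Big)\leq\frac\eps3 .
\]
Choose such a $\mu'$ with $|G_\lambda\mu-G_\lambda\mu'|\leq\eps/2$ on $K$. The function $U:=c_0h_\lambda-G_\lambda\mu'$ is a solution in $B_{5R}$, and $\sup_{B_{3R}}|U|\leq CH\leq\exp(\lambda^{1/30})$. By Lemma \ref{le:global}, for large $\lambda$ it is within $\eps/2$ on $\overline{B_R}$ of an element of the eigenspace.
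\end{proof}

\begin{corollary}\label{cor:domain}
In Lemma \ref{le:runge}, let $\eps\leq1/4$ and $K=\overline{B_R}\setminus\mathcal T$ with $\mathcal T$ open. Assume that $W:=c_0h_\lambda-G_\lambda\mu$, with values in $[-\infty,\infty)$, satisfies:
\begin{enumerate}
\item $W\leq-2\eps$ on $\partial B_R\cup(\overline{\mathcal T}\cap\overline{B_R})$;
\item the average of $W$ over $B_1$ is larger than $1/2$.
\end{enumerate}
Then some eigenfunction with eigenvalue $\lambda$ has a nodal domain contained in $B_R\setminus\mathcal T$.
\end{corollary}

\begin{proof}
By (2), $W(x)>1/2$ for some $x\in B_1$, and $x\in K$ by (1). The function $\phi$ of Lemma \ref{le:runge} is positive at $x$ and negative on $\partial K$. Its nodal domain through $x$ therefore lies in the interior of $K$.
\end{proof}

\section{Proof of Theorem \ref{th:upper}}\label{sec:examples}

In both cases we apply Corollary \ref{cor:domain}, with $\mathcal T$ a neighborhood of a network $\Gamma$ and $\mu$ carried by $\Gamma$. If $\Gamma$ passes within distance $t$ of every point of $B_R$, then the resulting nodal domain has inner radius at most $(1+o(1))t\lambda^{-1/2}$ in $(M,g)$.

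\subsection{Dimensions four and higher: a dyadic tree}
Fix $R=R(d)>1$ such that $h<0$ on $\partial B_R$. Let $m:=\frac12c_*\log\lambda$. For a small constant $\eta(d)>0$ chosen below, let $n$ be the largest integer with
\[
4^n\leq\eta\,m^{d-3}.
\]
Subdivide $[-R,R]^d$ dyadically. For $1\leq k\leq n$, join the center of each cube of generation $k$ to the center of its parent. As generation $0$, take the segment from $0$ to $(R,\dots,R)$. Generation $k$ then consists of $2^{kd}$ segments of length $\ell_k:=\sqrt d\,R\,2^{-k}$. Their union $\Gamma$, over $0\leq k\leq n$, passes within $\ell_n$ of each point of $B_R$.

Define
\[
\rho_k:=\frac{(n-k+1)^2}{m}\,\ell_k,\qquad
\mu:=A_0\sum_{k=0}^n\rho_k^{d-3}\sum_{e\text{ of generation }k}\Hc|_e,\qquad A_0:=\frac{3\cdot2^{d-2}}{c'},
\]
with $c'$ from \eqref{eq:kernelbounds}. Since $n=O(\log m)$, we have $\rho_k\leq\min(1,\ell_k)$ for large $\lambda$. Let $\mathcal T$ be the union of the open $\rho_k$-neighborhoods of the segments of generation $k$, for $0\leq k\leq n$. Take $c_0=1$.

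The mass of $\mu$ is small:
\[
\|\mu\|=A_0(\sqrt dR)^{d-2}m^{3-d}\sum_{k=0}^n4^k(n-k+1)^{2(d-3)}\leq C4^nm^{3-d}\leq C\eta .
\]
Here and below, $C$ does not depend on $\eta$.

From any point of $\Gamma$, follow the tree to $0$, then to $(R,\dots,R)$, and then move radially to $\partial B_{2dR}$. We have $\varrho\geq\rho_k$ on a segment of generation $k$, and $\varrho=1$ on the last piece. The integral in \eqref{eq:escape} is therefore at most
\[
\sum_{k=0}^n\frac{\ell_k}{\rho_k}+2dR\leq\frac{\pi^2}6m+2dR\leq c_*\log\lambda .
\]

If $x\in\overline{\mathcal T}$, then for some $k$ a segment of generation $k$ has a piece of length $\rho_k$ within distance $2\rho_k$ of $x$. Hence $\int|x-y|^{2-d}d\mu(y)\geq2^{2-d}A_0=3/c'$. By \eqref{eq:kernelbounds},
\[
W\leq h_\lambda+C\eta\ \text{ on }\overline{B_R},\qquad W\leq h_\lambda-3+C\eta\ \text{ on }\overline{\mathcal T}\cap\overline{B_R}.
\]
Also by \eqref{eq:kernelbounds}, the average of $W$ over $B_1$ is at least $7/8-o(1)-C\eta$. For $\eta$ small and $\lambda$ large, Corollary \ref{cor:domain} applies with $A=1$ and $\eps=|h(R)|/4$. Since
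\[
\ell_n\leq C(d)(\log\lambda)^{-\frac{d-3}2},
\]
this proves Theorem \ref{th:upper} for $d\geq4$.

\subsection{Dimension three: a periodic network}
Fix $b>\kappa$, and let $V$, $S$ and $\Gamma_0$ be given by Lemma \ref{le:theta}.

We first describe the limiting profile of $W$. Fix $R$ with $R^2\geq160/(1-V)$. With $t:=|x|^2/R^2$ and the Euclidean Laplacian, put
\[
W_0:=(1-t)^2-R^{-2},\qquad f:=(\Delta+1)W_0=(1-t)^2+R^{-2}(20t-13).
\]
Considering $t\geq7/10$ and $t<7/10$ separately, we find $f\geq V(1-t)^2+R^{-2}>0$ on $\R^3$. Consequently
\begin{equation}\label{eq:profile}
W_0=-R^{-2}\ \text{ on }\partial B_R,\qquad W_0-f/V\leq-R^{-2}\ \text{ on }\overline{B_R},\qquad W_0\geq\tfrac34\ \text{ on } B_1 .
\end{equation}
Let $\mu_\infty:=f\mathbf 1_{B_R}dx$. The function $W_0+G\mu_\infty$ is radial, is continuous, and solves the Euclidean Helmholtz equation in $B_R$. Hence there is a constant $c_0$ with
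\begin{equation}\label{eq:W0}
W_0=c_0h-G\mu_\infty\quad\text{on }\overline{B_R}.
\end{equation}

Next we discretize $\mu_\infty$. Let $\mu_0$ be $2\pi/V$ times the sum of the length measures of the segments of $\Gamma_0$, plus an atom of mass $a_0$ at each endpoint of these segments. By Lemma \ref{le:theta}(2), we can choose $a_0>0$ so that $\|\mu_0\|=S^3$. Put
\[
\Lambda:=\log\log\lambda,\qquad\delta:=\Lambda^{-1/2},\qquad\rho:=\Lambda^2/\log\lambda .
\]
Consider the closed cubes $Q$ of the grid $\delta S\Z^3$ that meet $\overline{B_R}$. In each of them place a scaled copy $\Gamma_Q$ of $\Gamma_0$, and the corresponding copy $\mu_Q$ of $\mu_0$, normalized to have mass $|Q|$. Thus $\mu_Q$ has linear density $2\pi\delta^2/V$ on each segment and mass $a_0\delta^3$ at each endpoint. Let
\[
\Gamma:=\bigcup_Q\Gamma_Q,\qquad\mu:=f\sum_Q\mu_Q,\qquad\mathcal T:=\{x:\dist(x,\Gamma)<\rho\}.
\]
Then $\mu\to\mu_\infty$ weakly as $\lambda\to\infty$, and $\|\mu\|$ stays bounded. The set $\Gamma$ passes within $b\delta$ of each point of $B_R$. It is connected because it contains the edges of the cubes, and its length is at most $C\delta^{-2}=C\Lambda$.

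Let $y_1$ be a point of $\Gamma$ farthest from the origin; then $|y_1|\geq R$. From any point of $\Gamma$, go to $y_1$ along a simple path in $\Gamma$, and then move radially to $\partial B_{6R}$. On the radial piece, the distance to each point of $\overline{B_R}$ increases. So $\varrho\geq\rho$ along the whole path, and the integral in \eqref{eq:escape} is at most $C\Lambda/\rho=o(\log\lambda)$.

We claim that, uniformly in $x$ as $\lambda\to\infty$,
\begin{align}
G_\lambda\mu(x)&\geq G\mu_\infty(x)-o(1)&&\text{for } x\in\overline{B_R},\label{eq:far}\\
G_\lambda\mu(x)&\geq G\mu_\infty(x)+f(x)/V-o(1)&&\text{for } x\in\overline{\mathcal T}\cap\overline{B_R}.\label{eq:near}
\end{align}
Fix $\eta\in(0,1)$. By \eqref{eq:kernel}, for a small $t_0>0$ and large $\lambda$ we have $G_\lambda(x,y)\geq(1-\eta)/(4\pi|x-y|)$ whenever $|x-y|\leq2t_0$. Take a continuous $\zeta$ with $\mathbf 1_{[0,t_0]}\leq\zeta\leq\mathbf 1_{[0,2t_0]}$, and split $G_\lambda$ into the near part $\zeta(|x-y|)G_\lambda$ and the remaining far part.

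The far part converges uniformly to a continuous kernel. Its integral against $\mu$ therefore converges uniformly on $\overline{B_R}$, to a function that differs from $G\mu_\infty$ by $O(t_0^2)$. The near part is nonnegative. Since $t_0$ can be taken arbitrarily small, this proves \eqref{eq:far}.

For \eqref{eq:near}, let $x$ be within $\rho$ of a point $x'$ of a segment $e$. Note that $\rho\leq\delta^4$ for large $\lambda$. If $x'$ is within $\delta^4$ of an endpoint of $e$, the atom there contributes at least $c\delta^3/\delta^4$ to the near part, and this tends to infinity. Otherwise $e$ extends by $\delta^4$ on both sides of $x'$, and it contributes at least
\[
\frac{1-\eta}{4\pi}\,\big(f(x)-o(1)\big)\,\frac{2\pi\delta^2}V\cdot2\int_0^{\delta^4}\frac{dr}{r+\rho}
=(1-\eta)\,\frac{f(x)-o(1)}V\cdot\frac{\log(1+\Lambda^{-4}\log\lambda)}{\Lambda}.
\]
The last factor tends to $1$. As $\eta$ and $t_0$ can be taken arbitrarily small, \eqref{eq:near} follows.

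By \eqref{eq:profile}--\eqref{eq:near}, the function $W=c_0h_\lambda-G_\lambda\mu$ is at most $-R^{-2}+o(1)$ on $\partial B_R\cup(\overline{\mathcal T}\cap\overline{B_R})$. By \eqref{eq:kernel}, the functions $y\mapsto\int_{B_1}G_\lambda(x,y)\,dx$ converge uniformly on bounded sets to a continuous limit. Hence the average of $W$ over $B_1$ tends to that of $W_0$, which is at least $3/4$.

Corollary \ref{cor:domain} now applies with $\eps=1/(4R^2)$. For every large admissible $\lambda$, it gives a nodal domain of inner radius at most
\[
(b+o(1))\,\lambda^{-1/2}(\log\log\lambda)^{-1/2}.
\]
Since $b>\kappa$ was arbitrary, Theorem \ref{th:upper} is proved. Together with Theorems \ref{th:lower} and \ref{th:centered}, it gives Corollary \ref{cor:main}. \qed

\end{document}
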